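# Conformal invariance of the level lines of the six-vertex model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the curves obtained by following the arrows of the six-vertex model with weights $\mathbf a=\mathbf b=1$ and $1\le\mathbf c<2$. Starting from the convergence of the height function to the Gaussian free field, we prove that the Dobrushin interface converges to $\mathrm{SLE}_4(\rho;\rho)$ for an explicit $\rho<0$. We also prove that the domains enclosed by the loops converge to those enclosed by the half-integer level lines of the field. For square ice, $\rho=1/\sqrt3-1$.

## 1 Introduction

### 1.1 Motivation

When a planar height function converges to the Gaussian free field (GFF), its level lines are expected to converge to those of the field, which are variants of $\mathrm{SLE}_4$ [SS09, SS13, WW17]. Convergence of the field does not imply this, since the limit is only a distribution; see the discussion in [BdT14].

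The GFF limit of the six-vertex model was recently established in the full plane [DKLM26, OAI26a] and in simply connected domains [A+26a]. At $\mathbf c=2$ the level lines are the loops of the random-cluster model with $q=4$. Averous, Duminil-Copin, He, Lammers and Manolescu [A+26b] proved that these converge to CLE(4); see also [OAI26b]. Their idea is that each loop encloses a fresh height function with constant boundary values. The outermost loops therefore converge to a two-valued local set of the GFF, and such sets are unique. Double random currents [DLQ21] and Ashkin–Teller currents [OAI26c] have also been identified with two-valued sets.

For $\mathbf c<2$, a level line leaves non-trivial weights along the boundary of the region it encloses. The boundary height seen from afar is then unknown, and may depend on the microscopic shape of the line. The question of what happens in this situation is raised in [A+26a]. To our knowledge, the limit of these curves was not known for any $\mathbf c<2$.

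We identify the limit, using the idea of [A+26b] twice. It first gives crossing estimates up to arbitrary rough boundaries. From these we deduce a height gap theorem, analogous to that of Schramm and Sheffield for the discrete GFF [SS09]. The same idea then identifies the loops.

### 1.2 Definition of the level lines

Let $\mathbb L=\delta\mathbb Z^2$ and let $\mathbb L^*$ be its dual. A *height function* $h$ is even on $\mathbb L$, odd on $\mathbb L^*$, and changes by one between a vertex and an incident face. An edge $e$ and its dual $e^*$ are the diagonals of a *tile*. The height is constant on at least one diagonal, and the tile is a *saddle* if it is constant on both. We give $h$ the weight $\mathbf c^{\#\text{saddles}}$. Its gradient is then a six-vertex configuration on the medial lattice with weights $1,1,\mathbf c$.

In each tile, declare *open* the diagonal on which $h$ is constant. At a saddle, choose the open diagonal with an independent fair coin. The *level lines* are the curves separating the open primal edges from the open dual edges. They follow the arrows, and a line with heights $k$ and $k+1$ on its two sides has *level* $k+\frac12$.

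An *even* (resp. *odd*) domain $D$ is a simply connected domain bounded by edges of $\mathbb L$ (resp. $\mathbb L^*$). Under the Dirichlet measure $\mathbb P_D^k$, the height on $\partial D$ is $k$, and the boundary edges are open and carry no weight.

A *Dobrushin domain* has an even left arc at height $0$ and an odd right arc at height $1$. Its two marked points are joined by a level line $\gamma_\delta$, the *interface*. All our domains lie in a fixed bounded set.

Set
$$\Delta=1-\frac{\mathbf c^2}2,\qquad \sigma^2=\frac2{\arccos\Delta},\qquad \lambda=\sigma\sqrt{\frac\pi8}.$$
The GFF has covariance $\sigma^2G$, where $G(x,y)\sim-\frac1{2\pi}\log|x-y|$ is the Dirichlet Green function. It jumps by $2\lambda$ across its level lines, and $2\lambda>1$ when $\mathbf c<2$.

*Throughout, $\mathbf c\in[1,2)$ is a value for which the full-plane height function converges to the GFF, as required in [A+26a].* This holds for $\mathbf c\ge\sqrt3$ [DKLM26] and near $\sqrt2$ [GMT17]. For the remaining values, including square ice ($\mathbf c=1$), the full-plane limit is the result of the preprint [OAI26a].

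### 1.3 Conformal invariance of the level lines

**Theorem 1.1 (Convergence of the interface).** *Let $\Omega_\delta$ be Dobrushin domains converging, with their marked points, to $\Omega$ in the Carathéodory sense. After uniformisation onto the unit disc, $\gamma_\delta$ converges in law, for the uniform distance on curves modulo reparametrisation, to $\mathrm{SLE}_4(\rho;\rho)$ with force points on either side of its starting point and*
$$\rho=\frac1{2\lambda}-1=\sqrt{\frac{\arccos\Delta}\pi}-1 .$$
*The convergence is joint with that of $h$, and the limit is the level line at height $\frac12$ of the limiting field.*

For $u,v>0$ with $u+v\ge2\lambda$, the *two-valued set* $\mathbb A_{-u,v}$ is the unique thin local set of the GFF that is connected to the boundary and whose harmonic function takes only the values $-u$ and $v$. It is a function of the field [ASW19].

Given a GFF $\Gamma$ in $\Omega$ and $z\in\Omega$, set $O_0=\Omega$ and $k_0=0$. Inside $O_n$, take the two-valued set with boundary values $k_n\pm(\frac12+\lambda)$. Let $O_{n+1}$ be the complementary component containing $z$, and let $k_{n+1}=k_n\pm1$ according to its boundary value. The loops $\partial O_n$ are level lines of $\Gamma$ at half-integer heights.

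**Theorem 1.2 (Convergence of the loops).** *Let $\Omega_\delta$ be even domains converging to $\Omega$ in the Carathéodory sense, and let $h\sim\mathbb P^0_{\Omega_\delta}$. Let $O_n^\delta$ be the interior of the $n$-th level line around $z$, counted from the outside, and let $k_n^\delta$ be the height on its inner side. Then $(h,(O_n^\delta,k_n^\delta)_{n\ge1})$ converges in law to $(\Gamma,(O_n,k_n)_{n\ge1})$, jointly for all rational $z\in\Omega$. The domains converge in the Carathéodory sense.*

We do not prove that the loops converge as curves.

**Corollary 1.3.** *In the scaling limit, two consecutive loops around $z$ have the same orientation with probability $2\lambda/(1+2\lambda)$. For square ice this equals $\sqrt3/(1+\sqrt3)$. The logarithm of the ratio of their conformal radii is distributed as the exit time of Brownian motion from $[-\pi,\pi/(2\lambda)]$.*

## 2 Proof of Theorem 1.1

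We first recall the percolation representation and extend the GFF limit to bounded boundary conditions. We then prove the crossing estimates and the height gap, and conclude with a martingale argument.

The constants $c,C,\alpha>0$ depend only on $\mathbf c$ and on the bounded set, unless indicated otherwise. The theorems of Koebe, Beurling, Wolff and Gehring–Hayman can be found in [Pom92].

### 2.1 The percolation representation

This representation comes from [GP23, Lis22, GL25]. Let $D$ be an odd domain and $G$ the subgraph of $\mathbb L$ inside it. Let $\partial G$ be the set of vertices of $G$ incident to a vertex of $\partial D$.

Under $\mathbb P^1_D$, set $\tau_v=+$ if $h(v)\equiv2\pmod 4$, and $\tau_v=-$ otherwise. Let $\xi$ contain every edge $e$ such that $h$ is not constant on $e^*$, and each saddle edge independently with probability $1/\mathbf c$. Let $E(\tau)$ be the set of edges whose endpoints have equal spins, and $k(\xi)$ the number of clusters of $\xi$. By Euler's formula, $(\tau,\xi)$ has law
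$$\mu(\tau,\xi)\propto(\mathbf c-1)^{|E(\tau)\setminus\xi|}\,2^{|\xi|+k(\xi)}\,\mathbf 1[\xi\subset E(\tau)].\tag{2.1}$$
Given $(\tau,\xi)$, the odd heights modulo $4$ are independent and uniform on the bounded faces of $\xi$.

Write $\xi^\pm$ for the edges of $\xi$ with spin $\pm$. Exchanging the two lattices gives an analogous pair $(\tau^\circ,\xi^\circ)$ on $\mathbb L^*$. A *boundary condition* for (2.1) consists of external fields, prescribed spins, and wirings between equal prescribed spins.

**Lemma 2.1.** *For every boundary condition, $(\tau,\xi^+,-\xi^-)$ is positively associated. Its law increases when fields or prescribed spins are raised, plus wirings are added, or minus wirings are removed. In particular, the least favourable conditioning outside a subgraph is that all spins be minus and all edges belong to $\xi$.*

*Proof.* The marginal of $\tau$ is proportional to $\mathbf c^{|E(\tau)|}Z(\{\tau=+\})Z(\{\tau=-\})$. Here $Z(S)$ is the average of $\prod_{uv\subset S}(1+s_us_v/\mathbf c)$ over signs $s$ that are constant on wired sets. By Griffiths' inequalities, $\log Z$ is supermodular, and a wiring multiplies $Z$ by an increasing function. This gives the claims for $\tau$. Given $\tau$, the sets $\xi^\pm$ are independent FK-Ising configurations on $\{\tau=\pm\}$, which gives the rest. ∎

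**Markov property.** Inside a given circuit of $\xi$, the height function has a Dirichlet law. A $\xi$-*crosscut*, meaning a path of $\xi$ between two vertices of $\partial G$, makes its two sides conditionally independent.

**Height monotonicity.** The height function satisfies the FKG lattice condition and is monotone in its boundary values [DKMO24, Section 2]. Single-site weights do not affect this.

**Circuit estimates.** Suppose that $|h|\le M$ on the boundary of a domain containing $B(x,2r)$, with $r/\delta$ large. By [DKMO24, Theorem 1.4],
$$\mathbb P\big[\text{a circuit with }h\ge k\text{ surrounds }B(x,r)\text{ in }B(x,2r)\big]\ge c(k,M).\tag{2.2}$$
A circuit with $h\ge3$ is separated from a boundary at height $0$ by a $\xi^+$-circuit. By Lemma 2.1, a tube of fixed shape therefore contains a $\xi^+$-crossing or circuit with probability bounded below, whatever the configuration away from the tube. This remains true if the tube overlaps a boundary made of $\xi^+$-edges, the missing edges being counted as present. The same holds for $\xi^-$ and on $\mathbb L^*$. We call these bounds *RSW*.

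**Marked domains.** Condition on a line of level $\frac12$. Its high side is a union of odd domains. Consider a boundary edge running along the line. Its tile has weight $1$ if the inner even vertex has height $2$. If that vertex has height $0$, the tile has weight $\mathbf c/2$, where the factor $\frac12$ comes from the coin.

We call such an edge *marked*. A *marked domain* is an odd domain $D$ with a set of marked boundary edges, and $\mathbb P_D$ is the corresponding reweighting of $\mathbb P^1_D$. Since $\mathbf c<2$, this is (2.1) with a nonnegative field. The low side of the line is described by the symmetry $h\mapsto1-h$ that exchanges the lattices.

For $x\in\mathbb L$, let $H_x$ be the increasing event that the outermost $\xi$-cluster containing or surrounding $x$ has spin plus. Height increments inside that cluster are symmetric, so
$$\theta_D(x):=\mathbb E_D[h(x)]=2\,\mathbb P_D[H_x]\in[1,2].$$
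By RSW, the functions $\theta_D$ are asymptotically equicontinuous away from the boundary.

### 2.2 Scaling limit of the height function

**Theorem 2.2** ([A+26a]). *In even, odd or Dobrushin domains converging in the Carathéodory sense, $h$ converges in law, against test functions of finite energy, to the GFF with the corresponding boundary values.*

A sequence of Dirichlet domains may have several limits, seen from different base points. The fields in them are asymptotically independent, because by RSW a crosscut separates them with high probability.

Under $\mathbb P^0_D$ we can write $h=\sum_C\epsilon_Cf_C$, where $C$ ranges over the clusters dual to $\xi$. Given $(\tau,\xi)$, the $\epsilon_C$ are independent signs, and $f_C$ is bounded by $2$ and supported in the filling of $C$.

Let $N(x,y)$ count the fillings containing both $x$ and $y$, and explore them from the outside. By RSW, each step has probability at least $c$ to halve the distance from $x$ to the boundary. Once that distance is below $|x-y|$, each step separates $x$ from $y$ with probability at least $c$. Hence
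$$\mathbb E[N(x,y)^k]\le C_k\big(1+\log^+|x-y|^{-1}\big)^k.\tag{2.3}$$

In a simply connected domain, let $\phi_{x,R}$ be a smooth probability density, radial around $x$ for the hyperbolic metric and supported at distance between $R$ and $R+1$. It averages a harmonic function to its value at $x$. The GFF tested against it has variance $O(e^{-R})$.

Harmonicity of correlations under bounded boundary conditions is proved in [A+26a] by reflection positivity. We need a statement in law, and derive it from Theorem 2.2. The noisy observation in the proof is borrowed from stochastic localisation [Eld13].

**Proposition 2.3.** *Let $D_\delta$ be simply connected, and let $O$ be a finite union of its Carathéodory limits. Suppose that $|h|\le2$ on $\partial D_\delta$, with arbitrary weights along the boundary. Then every subsequential limit of $h$ in $O$ has the form $X=\Gamma+\theta$. Here $\Gamma$ is a GFF in $O$, and $\theta$ is a possibly random harmonic function bounded by a constant.*

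*Proof.* Let $h^0$ have law $\mathbb P^0$ in the even domains formed by the faces of $\mathbb L$ contained in $D_\delta$. At distance $5\delta$ from $\partial D_\delta$ and beyond, $h$ and $h^0$ are mixtures of Gibbs measures whose boundary values differ by at most an even constant $M$. Heat-bath dynamics is monotone and commutes with even shifts, so there is a coupling with
$$|h-h^0|\le M.\tag{2.4}$$
Together with (2.3), this gives tightness.

Fix $f\in C_c^\infty(O)$ and put $\phi=-\nabla^2f$, $Y=e^{ih(\phi)}$ and $L=h(|\phi|)$. Let $S\Subset O$ be a finite union of squares, disjoint from the support of $f$ and separating it from $\partial O$. For $m>0$, we observe $y=mh+W$ on $S$, where $W$ is an independent white noise. Let $\Pi$ denote averaging over a partition of $S$ into small squares.

*Step 1: the Dirichlet case.* We claim that for $h=h^0$ and $Z\in\{Y,L\}$,
$$\mathbb E[Z\mid y]-\mathbb E[Z\mid\Pi y]\to0$$
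in probability, as $\delta\to0$ and then the partition is refined.

Write $h=h'+h''$, where $h''$ collects the clusters of diameter at most $\varepsilon$. Condition on everything except the signs in $h''$. The $\chi^2$-divergence of $y$ from $mh'+W$ is then
$$\mathbb E\big[e^{m^2\langle h''_1,h''_2\rangle}\big]-1\le\det(1-B^2)^{-1/2}-1 .$$
Here $h''_1,h''_2$ are independent copies, and $B=m^2(\langle f_C,f_{C'}\rangle_{L^2(S)})$ is indexed by the small clusters. The bound holds when $\|B\|<1$. Moreover
$$\|B\|_{\rm HS}^2\le Cm^4\iint_{|x-x'|\le C\varepsilon}N(x,x')^2,$$
whose mean tends to zero with $\varepsilon$ by (2.3). Similarly, $Z(h)-Z(h')$ is small in $L^2$.

The function $h'$ has bounded moments and is constant on every square that meets no large cluster. By RSW, $\|h'-\Pi h'\|_{L^2(S)}$ is therefore small in probability for fine partitions. It follows that $(Z(h'),y)$ is close in total variation to $(Z(h'),m\Pi h'+W)$. For the latter pair, conditioning on the observation is the same as conditioning on its image under $\Pi$. This proves the claim.

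*Step 2: comparison.* Let $\nu_y$ and $\nu_y^\pm$ be the posterior laws given $y$, for the priors $h$ and $h^0\pm M$. The likelihood is a product of single-site weights, so $\nu_y^-\le\nu_y\le\nu_y^+$ for every $y$. Hence
$$|\nu_y(Y)-\nu^-_y(Y)|\le\nu_y^+(L)-\nu_y^-(L).$$
By (2.4) and the Cameron–Martin formula, the three laws of $y$ are mutually contiguous for fixed $m$.

By Step 1, Bayes' formula and Theorem 2.2, we may compute $\nu_y^\pm$ in the Gaussian model. There $\Gamma(\phi)$ is independent of $\Gamma|_S$, so $\nu_y^-(Y)\to e^{-\sigma^2\|\nabla f\|^2/2}$. Also
$$\nu_y^+(L)-\nu_y^-(L)\to2M\int|\phi|\,u_m,\qquad u_m(x)=\mathbb E_x\big[e^{-\frac12\sigma^2m^2\,T_S}\big],$$
where $T_S$ is the time spent in $S$ by Brownian motion before it leaves $O$. As $m\to\infty$, $u_m\to0$ on the support of $f$. Averaging over $y$ shows that $X(-\nabla^2f)$ is centred Gaussian with variance $\sigma^2\|\nabla f\|^2$.

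*Step 3: conclusion.* These variables define a GFF $\Gamma$, and $\theta=X-\Gamma$ is harmonic by Weyl's lemma. Testing (2.4) against $\phi_{x,R}$ and letting $R\to\infty$ gives $|\theta|\le M$. ∎

We shall apply Proposition 2.3 conditionally on discrete explorations, through Skorokhod's representation. The field $\Gamma$ is then a GFF given the limit of the explored set.

**Lemma 2.4 (Shared boundaries).** *Let $O$ and $D$ be random simply connected domains. Suppose that $X=\Gamma^O+\theta^O$ in $O$ and $X=\Gamma^D+\theta^D$ in $D$, with bounded harmonic parts. Suppose that $\Gamma^O$ is a GFF given $O$, and $\Gamma^D$ is a GFF given $(O,D)$. Let $\beta$ be an independent Brownian motion. If $\beta$ stays in $D$ during a final time interval before leaving $O$, then $\theta^O(\beta_t)$ and $\theta^D(\beta_t)$ almost surely have the same limit.*

*Proof.* On this event, the conditional probability that $\beta$ leaves $D$ before $O$ tends to zero, by Lévy's zero-one law. By Beurling's estimate, $D$ eventually contains the hyperbolic ball of $O$ of radius $R+1$ around $x=\beta_t$. Then $\theta^O(x)-\theta^D(x)=\Gamma^D(\phi_{x,R})-\Gamma^O(\phi_{x,R})$. Both terms on the right have variance $O(e^{-R})$, and $R$ is arbitrary. ∎

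The next lemma is the identification argument of [A+26b].

**Lemma 2.5.** *Let $h$ have a Dirichlet or marked law, and suppose that it converges to a GFF plus a constant $m$. Let $K_\delta$ be a connected set of constant height attached to the boundary. Suppose that, given $K_\delta$ and the adjacent heights, its holes are independent and have Dirichlet or marked laws, up to symmetries. If the harmonic part in every limiting hole equals $m-u$ or $m+v$, then $K_\delta$ converges to $\mathbb A_{-u,v}$, jointly with the field and the boundary values.*

*Proof.* By RSW, a small ball is surrounded with high probability by a circuit enclosing a Dirichlet domain. Inside that domain, it is surrounded by circuits of both spins on the lattice of $K_\delta$. Hence the expected area of the $\varepsilon$-neighbourhood of $K_\delta$, within a compact set, tends to zero with $\varepsilon$.

By (2.3) and (2.4), applied in each hole, this neighbourhood contributes negligibly to $h(\phi)$. By Proposition 2.3, every subsequential limit of $K_\delta$ is therefore a thin local set with two boundary values. It is connected to the boundary, so uniqueness [ASW19] concludes. ∎

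### 2.3 Crossing estimates up to the boundary

Let $D$ be a marked domain, or a disjoint union of independent ones. Write $d(v)$ for the distance from $v$ to $\partial D$, and $D(v,R)$ for the component of $v$ in $D\cap B(v,R)$.

The *barrier* consists of the edges of $\xi^+$, together with the segments joining each plus vertex of $\partial G$ to the incident vertices of $\partial D$. An *escape path* is a curve in $D$ of diameter at least $2\delta$ that avoids the barrier and stays at distance at least $\delta/4$ from $\partial D$. Lines of level $\frac12$, when that large, are escape paths.

**Proposition 2.6.** *Let $r\ge C\delta$, and let $U$ be a union of components of $D\cap(B(x,2r)\setminus B(x,r))$. Given any configuration outside $U$, with probability at least $c$ no escape path crosses the annulus in $U$. Consequently, an annulus with radii $r<R$ is crossed with probability at most $C(r/R)^\alpha$.*

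By Lemma 2.1 we may assume that no edge is marked. The main step is the following lemma. Its proof adapts the renormalisation that Duminil-Copin, Manolescu and Tassion [DMT21] used for the random-cluster model. A two-valued set replaces their parafermionic input.

**Lemma 2.7.** *Let $w\in G$ and $d=d(w)$. Given any configuration outside $D(w,10d)$, with probability at least $c$ a $\xi^+$-path in this set joins $B(w,d/2)$ to $\partial G$.*

*Proof.* Let $p(R)$ be the infimum of this probability over all $D$ and $w$ with $d\le R$, under the least favourable conditioning. It is positive by finite energy. It suffices to bound the probability below by $\min\{p(d/2),c\}$ when $d/\delta$ is large.

*Step 1: removing the conditioning.* Under the conditioning, the even heights outside $D(w,10d)$ vanish. On $\mathbb L^*$ this is a measure of type (2.1). Its boundary inside $B(w,9d)$ consists of $\xi^\circ$-edges at height $1$. By simple connectivity, two such edges that are joined outside the domain within that ball lie on the same boundary arc. Thus RSW applies.

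With probability at least $c$, crosscuts of $\xi^\circ$ separate $D(w,6d)$ from the conditioned region. Exploring from the outside leaves the law $\mathbb P^1_{D'}$ in an odd domain $D'$ with $D(w,6d)\subset D'\subset D(w,10d)$. We work under this law, and aim to reach the boundary inside $D(w,6d)$.

*Step 2: many close approaches.* The holes of the outer face of $\xi$ are Dirichlet domains at height $0$ or $2$. By Lemma 2.5, the outermost $\xi$-circuit around $w$ converges, in the Carathéodory sense, to the loop of $\mathbb A_{-1,1}$ around $w$. Because $1<2\lambda$, this loop touches the boundary in an infinite set with positive probability [AS18].

In the unit disc, let $q(t)$ be the probability that the loop around $0$ meets the hyperbolic ball of radius $\frac1{10}$ centred at $1-t$. Near each touching point, the loop crosses the circle of radius $1-t$ for all small $t$. Rotation invariance and Fatou's lemma give $q(t)/t\to\infty$ as $t\to0$.

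Let $r=d/A$, with $A$ large. Consider the vertices $v\in D(w,5d)$ of a grid of mesh about $r/10$ that satisfy $d(v)\in[r,1.2r]$. Let $t(v)$ be the distance from the image of $v$ to the unit circle, when $(D',w)$ is mapped to $(\mathbb D,0)$. By Koebe's theorem, $t(v)\le CA^{-1/2}$.

Brownian motion from $w$ comes within $r/10$ of one of these vertices with probability at least $c$. It does so for a given $v$ with probability at most $Ct(v)$. Hence $\sum_vt(v)\ge c$, and $\sum_vq(t(v))$ tends to infinity with $A$, uniformly in $D'$.

Let $F_v$ be the event that $\xi^+$ joins $B(w,d/2)$ to $B(v,r/2)$. The outermost circuit has spin plus with probability $\frac12$. Given the circuit, RSW joins it to $B(w,d/2)$ with probability at least $c$. We now use Carathéodory compactness and pass to a $25r$-separated subfamily. For every $M$, we find $A$ such that, for $d/\delta$ large, there are vertices $v_1,\dots,v_n$ with $n\le CA^2$ and
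$$\sum_j\mathbb P[F_{v_j}]\ge M.$$

*Step 3: turning an approach into a connection.* The windows $D'(v_j,10d(v_j))$ are disjoint. Let $T_j$ be the event that $\xi^+$ has a circuit around $B(v_j,0.6r)$ in $B(v_j,0.9r)$, and joins $B(v_j,d(v_j)/2)$ to the boundary within the window. The event $F_{v_j}\cap T_j$ produces the desired connection.

Reveal the windows in order, generating a filtration $(\mathcal F_j)$. Then $\mathbb P[T_j\mid\mathcal F_{j-1}]\ge\varepsilon:=\min\{c\,p(d/2),n^{-2}\}$. Using independent uniform variables, thin $T_j$ to an event $T'_j$ whose conditional probability is exactly $\varepsilon$. The events $T_j'$ are independent. Positive association given $\mathcal F_{j-1}$ yields $\mathbb P[F_{v_j}\cap T_j']\ge\varepsilon\,\mathbb P[F_{v_j}]$. Therefore
$$\mathbb P\Big[\bigcup_j(F_{v_j}\cap T_j')\Big]\ge\varepsilon M-n^2\varepsilon^2\ge\varepsilon(M-1).$$
Taking $M$ large enough to absorb the constants finishes the proof. ∎

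For $v\in D$, measure *conformal diameters seen from $v$* by mapping the component of $v$ onto $\mathbb D$, with $v$ sent to $0$.

**Lemma 2.8.** *For each $\varepsilon>0$ there are $A,c>0$ with the following property. For every $v\in D$ there is an increasing event $E_v$, depending only on $D(v,Ad(v))$, whose conditional probability given the outside is at least $c$. On $E_v$, all escape paths have conformal diameter at most $\varepsilon$ seen from $v$.*

*Proof.* Let $d=d(v)$, and first assume that $d/\delta$ is large. Let $V$ be the component of $v$ in $\{y\in D(v,A'd):d(y)\ge\varepsilon'd\}$.

Brownian motion from $v$ follows a given conformal sector of opening $\varepsilon/10$ to the boundary with probability $c(\varepsilon)$. It leaves $B(v,A'd)$ before leaving $D$ with probability at most $CA'^{-1/2}$. So for $A'$ large and $\varepsilon'$ small, $V$ contains the image of $B(0,1-\varepsilon/10)$. In each sector it also contains a path leading to a point $y$ with $d(y)=\varepsilon'd$. The set $D(y,10d(y))$ has conformal diameter at most $C\sqrt{\varepsilon'}$.

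Let $E_v$ require a net of $\xi^+$-circuits of size $\varepsilon'd/100$ on the $0.6\varepsilon'd$-neighbourhood of $V$, and the connection of Lemma 2.7 at each of these finitely many $y$. The probability bound follows from RSW and positive association.

If $d/\delta$ is bounded, let $E_v$ require that all spins near $D(v,A'd)$ be plus and all edges near it belong to $\xi$. This has bounded cost. If $d$ is so small that escape paths cannot meet this set, require nothing. By Beurling's estimate, curves avoiding the set have small conformal diameter. ∎

*Proof of Proposition 2.6.* Fix a small $\kappa>0$. A crossing contains a subpath that starts on the middle circle and is stopped at distance $\kappa r$ from its start. Finitely many circuits exclude the subpaths starting at distance at least $2\kappa r$ from $\partial D$.

For the other subpaths, the endpoints are at hyperbolic distance at least $c$. By the Gehring–Hayman theorem, the geodesic $g$ joining them has diameter at most $C\kappa r$. Let $C_0$ be a large constant. Choose $\varepsilon$ so that the subpath forces $E_v$ to fail for every $v$ within hyperbolic distance $C_0$ of $g$. Then choose $\kappa$ so that these events depend only on $U$.

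Say that a Whitney square of $D$ has *order* $j$ if its side is about $2^{-j}r$. The geodesic has length at least $\kappa r$. So for $j_0$ large, one of two things happens.

- It meets a square of order at most $j_0$. This is excluded by boundedly many events $E_v$.
- For some $j>j_0$, it meets at least $2^j/j^3$ squares of order $j$.

In the second case, there are at most $C2^{4j}$ choices for the first and last such squares. They determine $g$ between them up to a bounded hyperbolic distance. They therefore determine at least $c2^j/j^3$ events $E_v$ with disjoint supports, all of which fail. The total probability of the second case is at most
$$\sum_{j>j_0}C2^{4j}e^{-c2^j/j^3}\le\tfrac12 .$$
Positive association combines these increasing events. Iterating over dyadic annuli gives the last assertion. ∎

**Corollary 2.9.**

1. *Consider an annulus with radii $C\delta\le r<R$ whose inner disc meets the boundaries of two marked domains $D$ and $D'$. Let $x$ lie on one side of the annulus. If the domains and their marks coincide on the component of $x$ in the union of that side and the annulus, then $|\theta_D(x)-\theta_{D'}(x)|\le C(r/R)^\alpha$.*
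2. *For marked domains, the function $\theta$ in Proposition 2.3 is deterministic, and is the locally uniform limit of $\theta_{D_\delta}$.*

*Proof.* Let $\mu_0$ be the measure on the common part with the least favourable boundary condition. By Proposition 2.6, with $\mu_0$-probability at least $1-C(r/R)^\alpha$, a family of $\xi^+$-crosscuts separates $x$ from the far side of the annulus. Consider the family closest to $x$.

Under either measure, the probability that this family is $\chi$, with configuration $\omega$ on the side of $x$, factorises as $\mu[\chi\subset\xi^+]\,\mu_\chi[\omega]$. The second factor is the same for both measures, and the first is at least $\mu_0[\chi\subset\xi^+]$. The two laws of $(\chi,\omega)$ are thus within total variation distance $C(r/R)^\alpha$. They determine $H_x$, which proves the first claim.

For the second claim, take two distinct prime ends. By Wolff's lemma and Beurling's estimate, small neighbourhoods of them are shielded by annuli of large modulus, in disjoint parts of the domain. The same factorisation shows that the fields in these neighbourhoods are nearly independent.

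The function $\theta$ is bounded, and $\theta(x)$ is approximated by $X(\phi_{x,R})$. Hence $\mathrm{Cov}(\theta(x),\theta(x'))\to0$ as $x$ and $x'$ approach the two prime ends. The mean value property gives $\mathrm{Var}\,\theta(x)=0$. Equicontinuity of $\theta_{D_\delta}$ concludes. ∎

### 2.4 The height gap

Toss a coin in every tile, and triangulate the tile along the chosen diagonal. On boundary tiles, use the boundary edge. Call a vertex *low* if $h\le0$. The lines of level $\frac12$ are the boundaries of the low clusters of this triangulation. For fixed coins, low clusters grow when $h$ decreases.

Let $\Omega_\delta\to\Omega$ be Dobrushin domains, or even domains at height $0$ with arbitrary fields along the boundary. Let $K$ be the low cluster of the even boundary. Given $K$, its holes are independent marked domains. Let $D_\delta$ be the hole containing a fixed point $z\in\Omega$.

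**Proposition 2.10 (Height gap).** *Every sequence $\delta\to0$ has a subsequence for which there is a constant $a\in[1,2]$ with the following property. Take any $\Omega_\delta$ and $z$ as above, and any subsequential limit $(D,\theta)$ of $(D_\delta,\theta_{D_\delta})$. Let $\beta$ be an independent Brownian motion from $z$, with exit time $T$ from $D$. Then $\theta(\beta_t)\to a$ as $t\uparrow T$, almost surely on $\{\beta_T\in\Omega\}$.*

As in [SS09], we look at the boundary from a point chosen by harmonic measure. We graft an independent piece of level line near this point, at a cost that does not depend on the scale. A bounded harmonic function is almost constant near a typical boundary point. The boundary value must therefore agree with an independent random variable, which forces it to be constant.

*Proof.* We drop the index $\delta$.

*Step 1: the graft.* Fix a scale $r$ and let $t=r/10$. Let $\mu_0$ be the measure in $B(0,3t)$ with the least favourable boundary condition. Let $\chi$ be the innermost $\xi^+$-circuit around $B(0,t)$, and shift heights so that $\chi$ has height $2$. Let $\ell$ be the innermost loop of level $\frac12$ around $B(0,t/4)$ whose inner side is low.

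With probability at least $c$, both exist and $\ell\subset B(0,t)$. Indeed, RSW provides $\xi^+$-circuits around $B(0,t)$ and in $B(0,t)\setminus B(0,t/2)$ that are connected to each other. Inside the latter, (2.2) provides a low circuit. Let $\nu$ be the law of $\ell$ conditioned on this existence event.

For small $s>0$, let $p$ be the first point of the real axis, coming from $-\infty$, at distance $sr$ from $\ell$. By Corollary 2.9, there is a function $\Lambda=\Lambda(\ell)\in[0,2]$ such that
$$|\theta_{D'}(p)-\Lambda|\le Cs^\alpha\tag{2.5}$$
whenever $D'$ coincides with the marked exterior of $\ell$ on the component of $p$ in $B(p,r/100)$. We choose the subsequence so that $\Lambda$ converges in law, to $\Lambda_{r,s}$ say, for all dyadic $r$ and $s$. This choice does not involve $\Omega$.

*Step 2: inserting the graft.* Let $T_r$ be the first time at which $\beta$ is within distance $r$ of $\partial D$, and set $w=\beta(T_r)$. We work on the event that $T_r>0$ and that $w$ is at distance at least $10r$ from $\partial\Omega$.

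Let $x$ be a point of $\partial D$ nearest to $w$, and let $m$ be the midpoint of $[w,x]$. Round both to a subgrid of $\mathbb L$ of mesh about $10^{-4}r$. Rotating by $\pi$ if necessary, assume $\mathrm{Re}(x-m)\ge0$. Let $R$ and $R^+$ be the neighbourhoods of $[m,x]$ of widths $r/200$ and $r/100$.

Keeping $K$ and $\beta$, resample the configuration in $D$ as follows. First draw $\ell$ from $\nu$, independently, and centre it at $m$. Then draw the rest given $\ell$ and the event
$$\mathcal N=\{\text{no low path in }D\text{ outside }\ell\text{ joins }R\text{ to the complement of }R^+\}.$$
We claim that the new law is at most $C\,\mathbb P_D$.

For a fixed circuit $\chi$ around $B(m,t)$, Lemmas 2.1 and 2.7 give
$$\mathbb P_D[\chi\subset\xi^+,\ \chi\text{ is joined to }\partial G\text{ in }\xi^+]\ge c\,\mu_0[\chi\subset\xi^+].$$
On this event $\chi$ has height $2$, and the law inside it is Dirichlet. Summing over $\chi$ shows that $\mathbb P_D[\ell=\ell_0]\ge c\,\nu(\ell_0)$ for every $\ell_0$.

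It remains to bound $\mathbb P_D[\mathcal N\mid\ell]$ from below. The event is increasing in $h$, so we may remove all marks. We then have Dirichlet values $1$ on both boundary components of the region between $\ell$ and $\partial D$. This is a measure of type (2.1) on $\mathbb L^*$, conditioned on the two components having equal heights.

By RSW, with probability at least $c$, paths of $\xi^\circ$ in $R$ join the two components and cut $[m,x]$ off from the complement of $R$. This event forces equal heights, so the conditioning only increases its probability. Exploring outwards from $[m,x]$ leaves odd domains with Dirichlet values $1$.

By Proposition 2.6, with probability at least $c$, no line of level $\frac12$ in these domains meets $B(w,2r)$ and has diameter $r/400$ or more. Every low cluster is enclosed by a line of level $\frac12$, so $\mathcal N$ follows. This proves the claim.

*Step 3: attaching the graft.* Call a path *$M$-high* if $h>M$ on it and consecutive vertices share a tile. We first check that
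$$\mathbb P\big[\text{an }M\text{-high path in }B(w,2r)\text{ has diameter}\ge r/1000\ \big|\ K,\beta\big]\le Ce^{-cM}.\tag{2.6}$$
Outside the holes of $K$ we have $h\le1$, and inside them $h$ is dominated by the Dirichlet measure at height $3$. Under that measure, with probability at least $c$, the $\xi^\circ$-cluster of the boundary leaves only gaps of diameter less than $r/1000$ in $B(w,2r)$. If this fails, explore that cluster and the adjacent dual clusters. What remains are Dirichlet domains whose heights have increased by at most $2$. Iterating proves (2.6). By Step 2, the bound still holds after the insertion.

Now reveal $h$ outside $R$, together with the $M$-high paths attached to the outside and their neighbours. The unrevealed set has boundary values at most $M$. Except with probability $Ce^{-cM}$, it contains the $r/400$-neighbourhood of $[m,x]$. In the exceptional case we discard the configuration.

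Otherwise, by (2.2), a low circuit around the $r/1000$-neighbourhood of $[m,x]$ has conditional probability at least $c(M)$. This event is decreasing. We may therefore replace $h$ in the unrevealed set by some $h'\le h$ drawn from the law conditioned on it. The coins are unchanged. For fixed $(m,x)$, this operation maps $\mathbb P$ to a measure bounded by $C(M)\,\mathbb P$.

Let $K'$ and $D'$ be the new cluster and hole. The low circuit meets both $K$ and the inner side of $\ell$, so $K'$ contains both. By $\mathcal N$,
$$K'\cap D\subset R^+\cup\mathrm{int}(\ell)\subset B(x,2r/3).$$
This has three consequences.

- The path $\beta[0,T_r]$ stays in $D'$, at distance at least $r/4$ from its boundary.
- The ball $B(p,r/100)$ avoids $R^+$, so (2.5) applies to $D'$. Moreover, $p$ is within hyperbolic distance $L(s)$ of $w$ in $D'$. To see this, go from $w$ towards $m$, follow $\partial B(m,2t)$ to its leftmost point, and then move horizontally to $p$.
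- The point where $\beta$ first comes within $r$ of $\partial D'$ lies in $B(w,3r)$. So $(h',\beta)$ determines $(m,x)$ up to boundedly many choices.

By the last point, the law of the modified configuration and $\beta$ is at most $C(M)$ times the original law. The constant depends on neither $r$ nor $s$.

*Step 4: conclusion.* In the limit, $\theta$ is bounded and harmonic, so $\theta(\beta_t)$ converges to some $\Theta$. The conditional variance $v(\beta_t)$ of $\Theta$ tends to zero almost surely. By Harnack's inequality, $|\theta(y')-\theta(y)|\le e^Lv(y)^{1/2}$ whenever $y'$ is within hyperbolic distance $L$ of $y$.

Let $\mathcal B$ be the discrete event that $T_{r/10}>0$ and that $\theta_D$ oscillates by more than $s$ on the hyperbolic $L(s)$-neighbourhood of $\beta[T_{r_0},T_{r/10}]$. The previous paragraph gives
$$\lim_{r_0\to0}\ \sup_{r<r_0}\ \limsup_{\delta\to0}\ \mathbb P[\mathcal B]=0 .$$
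By Step 3, the same holds for the modified configuration.

Let $z_0=\beta(T_{r_0})$, with $T_{r_0}$ defined from $D$. If the modified configuration is not in $\mathcal B$, then $|\theta_{D'}(p)-\theta_{D'}(z_0)|\le s$. Corollary 2.9 gives $|\theta_{D'}(z_0)-\theta_D(z_0)|\le C(r/r_0)^\alpha$.

Combine these bounds with (2.5). Let $\delta\to0$, then $r\to0$, then $r_0\to0$, and finally $M\to\infty$. We obtain
$$\lim_{r\to0}\mathbb P\big[\beta_T\in\Omega,\ |\Theta-\Lambda_{r,s}|>Cs^\alpha\big]=0,$$
where $\Lambda_{r,s}$ is independent of $(D,\theta,\beta)$. As $s$ is arbitrary, $\Theta$ is almost surely constant on $\{\beta_T\in\Omega\}$. The law of $\Lambda_{r,s}$ does not depend on $\Omega$ or $z$, so neither does this constant. ∎

### 2.5 Proof of Theorem 1.1

*Step 1: tightness.* We verify Condition G2 of Kemppainen and Smirnov [KS17]. Stop the interface at a stopping time, and consider an annulus whose inner circle meets the boundary of the slit domain. We must show that an unforced crossing has probability less than $\frac12$ when the modulus is large. Such a crossing takes place in a component that borders only one of the two boundary arcs. By symmetry, it suffices to treat the union $U$ of the components bordering the right arc.

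A crossing of $U$ by the interface produces a low crossing. This event is decreasing in $h$, so we may remove the marks on the right arc. The resulting measure is of type (2.1) on $\mathbb L^*$, with the right arc made of $\xi^\circ$-edges.

Split the annulus into three annuli of equal modulus. By RSW, with high probability, $\xi^\circ$-crosscuts in the inner and outer ones cut off the middle part of $U$. Exploring from both ends leaves odd domains with Dirichlet values $1$. There, a low crossing of the middle annulus forces a crossing by a line of level $\frac12$. This is unlikely by Proposition 2.6.

By [KS17], the uniformised interfaces are tight. Their subsequential limits are curves with continuous Loewner driving functions, and the driving functions converge as well. The condition is conformally invariant. So at any stopping time, a given prime end other than the tip and the target is almost surely not approached later.

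Fix a joint subsequential limit $(\gamma,X)$ of $(\gamma_\delta,h)$, along which Proposition 2.10 holds. Write $a=\frac12+b$.

*Step 2: boundary values.* Consider a component of $\Omega\setminus\gamma$ to the right of $\gamma$. By Corollary 2.9, the field there is a GFF plus a harmonic function. This function has boundary value $\frac12+b$ on $\gamma$, by Proposition 2.10. It has boundary value $1$ on the right arc, by Lemma 2.4 and Theorem 2.2. By symmetry, the boundary values in the left components are $\frac12-b$ and $0$.

Now stop $\gamma$ at a capacity time $t$, and let $\Omega_t$ be the component containing the target. By Proposition 2.3, given $\gamma[0,t]$, the field in $\Omega_t$ is a GFF plus a bounded harmonic function $\theta_t$.

The exit point of an independent Brownian motion from $\Omega_t$ is almost surely not approached by the rest of $\gamma$. So Lemma 2.4 applies, and $\theta_t$ has boundary values
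$$0,\qquad \tfrac12-b,\qquad \tfrac12+b,\qquad 1$$
on the left arc, the left side of $\gamma[0,t]$, its right side and the right arc respectively. In particular, $\theta_t$ is determined by $\gamma[0,t]$.

The same holds if $t$ is replaced by $t\wedge\tau_n$, where $\tau_n$ is the first time at which the half-plane Loewner image of a point $z$ has imaginary part $1/n$. These times are continuous functions of the driving function.

*Step 3: identification.* Let $\phi$ be a radial probability density supported close enough to $z$, and let $G_t$ be the Green function of $\Omega_t$. By Step 2, up to time $\tau_n$,
$$\theta_t(z)=\mathbb E\big[X(\phi)\mid\gamma[0,t]\big],\qquad\theta_t(z)^2+\sigma^2G_t(\phi,\phi)=\mathbb E\big[X(\phi)^2\mid\gamma[0,t]\big].$$
Both are continuous martingales.

The function $\frac\lambda b(\theta_t-\frac12)$ equals $\mp\lambda$ on the two sides of the curve. On the two arcs it equals $\mp\lambda(1+\rho_b)$, where $1+\rho_b=1/(2b)$. By [MS16, Theorem 2.4], a curve with continuous driving function is an $\mathrm{SLE}_4(\rho_b;\rho_b)$ exactly when this harmonic function is a continuous local martingale at each point, until that point is swallowed. Hence $\gamma$ is an $\mathrm{SLE}_4(\rho_b;\rho_b)$.

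For this process, $\frac\lambda b\theta_t(z)$ has quadratic variation $\sigma^2(G_0-G_t)(\phi,\phi)$ [SS13, WW17]. The second martingale says that $\theta_t(z)$ has the same quadratic variation. Therefore
$$b=\lambda,\qquad a=\tfrac12+\lambda,\tag{2.7}$$
whatever the subsequence.

Finally, Step 2 describes $X$ in the complement of $\gamma$, and a small neighbourhood of $\gamma$ contributes negligibly, as in Lemma 2.5. Thus $(\gamma,X)$ is the level line coupling. In this coupling $\gamma$ is a function of $X$ [WW17]. ∎

## 3 Proofs of Theorem 1.2 and Corollary 1.3

*Proof of Theorem 1.2.* We argue by induction on $n$. Suppose that, given the first $n$ generations of loops, the domain containing $z$ has boundary height $k$, and that the field in it converges to a GFF plus a constant $m$ with $|m-k|<1$. For $n=0$, this is Theorem 2.2.

Let $K_\delta$ be the open cluster of the boundary of that domain. Its holes are bounded by the loops of the next generation, which have level $k\pm\frac12$.

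Consider a hole of level $k+\frac12$. After shifting heights, and exchanging the lattices if $k$ is odd, it is a hole of the low cluster of Section 2.4. Its harmonic part is at least $k+1$, which exceeds $m$. By Lemma 2.4, Brownian motion almost surely leaves the hole before it reaches the boundary of the ambient domain.

Proposition 2.10 and (2.7) then show that the harmonic part is the constant $k+\frac12+\lambda$. By symmetry, it is $k-\frac12-\lambda$ in the holes of level $k-\frac12$. Lemma 2.5 identifies the limit of $K_\delta$ as the two-valued set with these boundary values.

In each new hole, the constant differs from the boundary height by $\lambda-\frac12\in(0,1)$, so the induction continues. All the limits are functions of $\Gamma$, which gives joint convergence in $n$ and $z$. ∎

*Proof of Corollary 1.3.* Suppose that the height increased across the $n$-th loop. The field in $O_n$ then has boundary value $k_n-\frac12+\lambda$, so the next set is $\mathbb A_{-2\lambda,1}$ relative to this value.

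By [ASW19], the change in boundary value at $z$ and the decrease in logarithmic conformal radius are distributed as the exit point and exit time from $[-2\lambda,1]$ of a Brownian motion with variance $\sigma^2/(2\pi)$ per unit time. Rescaling to unit variance gives the interval $[-\pi,\pi/(2\lambda)]$. The orientation is repeated when the motion exits at the upper end. This has probability $2\lambda/(1+2\lambda)$. ∎
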